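# Square-Root Soundness for the Line-versus-Point Test over Prime Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if the degree-$d$ line-versus-point test over a prime field $\mathbb F_p$ accepts with probability $\varepsilon$, then the point table has agreement at least $\varepsilon-C\sqrt{d/p}$ with a polynomial of total degree at most $d$. The constant $C$ is absolute, and the result holds for every degree and any number of variables. The best previous soundness threshold was of order $(d/p)^{1/3}$. We also show that the exponent $1/2$ cannot be increased, which determines the soundness exponent over prime fields. The square-root bound extends to every field $\mathbb F_q$ of characteristic at least $q/d$.

## 1. Introduction

Let $\mathbb F_q$ have characteristic $p$, and let $n\ge2$ and $1\le d<q$. The *line-versus-point test* is given a function $f:\mathbb F_q^n\to\mathbb F_q$ and, for each affine line $\ell$, a polynomial $P_\ell$ of degree at most $d$ on $\ell$. It picks a uniformly random incident pair $x\in\ell$ and accepts if $P_\ell(x)=f(x)$. We write $\operatorname{agr}(f,F)=\Pr_x[f(x)=F(x)]$.

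The basic quantitative question is the following; see [DKTZ26].

> What is the largest $\tau$ for which there are constants $C,c>0$ such that acceptance probability $\varepsilon\ge C(d/q)^\tau$ forces $\operatorname{agr}(f,F)\ge c\varepsilon$ for some $F$ of total degree at most $d$?

### Previous results

The test was introduced by Rubinfeld and Sudan [RS96] and is a central ingredient of algebraic PCPs.

- Polishchuk and Spielman [PS94] and Friedl and Sudan [FS95] analyzed it for $\varepsilon$ close to $1$, over fields of size $O(d)$.
- Arora and Sudan [AS03] handled small $\varepsilon$, over fields of size at least quartic in $d$.
- Harsha, Kumar, Saptharishi and Sudan [HKSS24] proved that some $\tau>0$ works, and raised the problem of the optimal tradeoff between $\varepsilon$ and $q$.
- Kominers, Thaler and Zheng [KTZ26] obtained $\tau=1/3$. The November 2026 revision of their report, with Dao [DKTZ26], announces that cube-root soundness is optimal in general.

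To our knowledge, $1/3$ was also the best exponent known over prime fields, even for $n=2$.

### New results

We show that over prime fields the answer is exactly $\tau=1/2$.

**Theorem 1.** There is an absolute constant $C$ with the following property. Put
$$\sigma=\sqrt{\max\{d/q,\ 1/p\}}.$$
Suppose the test accepts with probability $\varepsilon$. Let $\mathcal F$ be the set of polynomials $F$ of total degree at most $d$ with $\operatorname{agr}(f,F)\ge2\sigma$. Then $|\mathcal F|\le1/\sigma$, and:

(a) $\Pr_{x\in\ell}\big[P_\ell(x)=f(x)\text{ and }P_\ell\ne F|_\ell\text{ for all }F\in\mathcal F\big]\le C\sigma$.

(b) Some $F$ of total degree at most $d$ has $\operatorname{agr}(f,F)\ge\varepsilon-C\sigma$.

If $q$ is prime, or more generally if $p\ge q/d$, then $\sigma=\sqrt{d/q}$. This is the Johnson threshold up to a constant factor. Soundness $\varepsilon$ is therefore achieved over prime fields of size $O(d/\varepsilon^2)$, in place of $O(d/\varepsilon^3)$.

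Theorem 1 also shows that any example with $\varepsilon\ge 2C\sqrt{d/q}$ and global agreement below $\varepsilon/2$ must use an extension field of characteristic $O(\varepsilon^{-2})$.

**Theorem 2.** Fix $d\ge1$, $n\ge2$ and $0<\gamma<1$. For primes $p\to\infty$, there are tables over $\mathbb F_p^n$ that are accepted with probability at least $(\gamma/2-o(1))p^{-1/2}$, while every $F$ of total degree at most $d$ satisfies
$$\operatorname{agr}(f,F)\le(2\gamma^3+o(1))p^{-1/2}.$$

Given $c>0$, take $4\gamma^2<c$. Theorem 2 then excludes every $\tau>1/2$. For each fixed $d$, the soundness threshold over $\mathbb F_p$ is thus $\Theta(p^{-1/2})$. We do not claim that $\sqrt{d/p}$ is necessary when $d$ grows with $p$.

### Method and credit

A polynomial of $(1,1,d)$-weighted degree $D$ has on the order of $D^3/d$ coefficients. Making it vanish on the graph of $f:\mathbb F_q^2\to\mathbb F_q$ by a dimension count needs $D\approx(dq^2)^{1/3}$. Forcing it to vanish along the line polynomials needs $D<\varepsilon q$. These two requirements give the cube root.

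Our setup resembles that in the work of Chiesa, Weissenberg, Yogev and Zheng on affine combiners for proximity gaps [CWYZ26]. They interpolate one polynomial $Q$ with Guruswami–Sudan multiplicities [GS99], so that $Q(X,aX+b,P(X))=0$ for all good candidates $P$ on the whole two-parameter family of lines. They count degenerate lines through the content of $Q$ and resultants. Their gain comes from comparing exceptional counts with $q^2$ instead of $q$.

We also compare exceptional counts with $q^2$, and we work with an interpolant whose degree is *much larger than $q$*. For $h\approx\sqrt{q/d}$, the argument has three steps.

1. Interpolate $Q$ of degree about $hq$ inside the ideal $(X^q-X,Y^q-Y)^{h-1}$. On each line, the zeros forced by this ideal account for all but $O(q)$ of the degree.
2. Show that $Q$ vanishes to high order along so many curves that almost all of them lie on factors of multiplicity at least $2h$.
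3. Show that the product of those factors, each taken once, has degree only $O(q/h)=O(\sqrt{dq})$.

On a line of slope $a$ we have $Y^q-Y=a(X^q-X)$. Step 1 thus amounts to adding a slope variable, a device that Lewko used for point-line incidences [Lew26]. Step 2 is in the spirit of Dyson's lemma [Dys47].

We finish the planar case with the Hensel lifting argument of [HKSS24]. For general $n$ we give a version of the self-correction argument of [AS03, STV01, HKSS24] that loses only a constant factor.

## 2. Tools

We use four standard results.

**Multiplicity Schwartz–Zippel [DKSS13].** A nonzero $g\in\mathbb F_q[X,Y]$ satisfies $\sum_{x\in\mathbb F_q^2}\operatorname{mult}_xg\le q\deg g$.

**Bézout [Ful, §3.3 and §5.3; Har77, §V.1].** Let $K$ be a field and let $A,B\in K[U,V]$ be nonzero and coprime. For $z\in K^2$, put
$$i_z(A,B)=\dim_KK[[U-z_1,V-z_2]]/(A,B).$$
Then $i_z(A,B)\ge\operatorname{mult}_zA\cdot\operatorname{mult}_zB$. The sum $\sum_zi_z(A,B)$ is at most $\deg A\deg B$. By Bézout's theorem on $\mathbb P^1\times\mathbb P^1$, the sum is also at most
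$$\deg_UA\,\deg_VB+\deg_VA\,\deg_UB.$$

**Hensel's lemma.** Let $G(\mathbf X,Z)$ be a polynomial over a field, with $G(0,z)=0$ and $G_Z(0,z)\ne0$, where $G_Z=\partial G/\partial Z$. There is a unique formal power series $\Phi(\mathbf X)$ with $\Phi(0)=z$ and $G(\mathbf X,\Phi)=0$.

**The low-error test ([FS95], as stated in [HKSS24, Theorem 1.2]).** There is an absolute constant $C_0$ such that the following holds for $q>C_0d$ and $0<\delta<0.01$. If the test rejects with probability at most $\delta$, then the point table differs from some polynomial of total degree at most $d$ on at most a $4\delta$ fraction of points.

We also need three elementary lemmas.

**Lemma 3 (weighted multiplicities).** Give $U,V$ positive integer weights $w_1,w_2$, and let $v(A)$ be the least weight of a monomial of $A$. For nonzero coprime $A,B\in K[U,V]$,
$$i_0(A,B)\ge\frac{v(A)v(B)}{w_1w_2}.$$

*Proof.* Substitute $U=s^{w_1}$ and $V=t^{w_2}$. The ring $K[[s,t]]$ is free of rank $w_1w_2$ over $K[[U,V]]$, so the substitution multiplies $i_0(A,B)$ by $w_1w_2$. The substituted polynomials have ordinary multiplicities $v(A)$ and $v(B)$ at the origin. ∎

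**Lemma 4 (Johnson bound).** Suppose some subsets of a finite set have densities at least $\alpha>0$, and their pairwise intersections have densities at most $\alpha^2/2$. Then their densities sum to at most $2$. In particular, there are at most $2/\alpha$ of them.

*Proof.* Suppose there are $N$ sets, with densities summing to $S\ge N\alpha$. Cauchy–Schwarz applied to the sum of their indicators gives $S^2\le S+N^2\alpha^2/2\le S+S^2/2$. ∎

**Lemma 5 (sampling).** Let $S$ be a random $s$-element subset of a finite set $\Omega$, where $s\ge2$. Suppose all pairs of distinct elements are equally likely to lie in $S$. If $b:\Omega\to[0,1]$ has mean $\beta$, then its average over $S$ has mean $\beta$ and variance at most $\beta/s$.

Consequently, if $\mathcal L$ is a $\theta$ fraction of the lines of $\mathbb F_q^n$ and $b:\mathbb F_q^n\to[0,1]$ has mean $\beta$, then
$$\mathbb E_{x\in\ell}\big[1_{\mathcal L}(\ell)\,b(x)\big]\le\theta\beta+\sqrt{\theta\beta/q}.\tag{1}$$

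*Proof.* List $S$ in random order. Any two entries form a uniform pair of distinct elements of $\Omega$, so their $b$-values have nonpositive covariance. Each value has mean $\beta$ and variance at most $\beta$. This proves the first claim. For (1), take $S$ to be a random line and apply Cauchy–Schwarz. ∎

## 3. A low-degree surface containing the line polynomials

In Sections 3 and 4 we take $n=2$ and fix a positive integer $h$ with
$$100h^2<\min\{p,\ q/d\}.\tag{2}$$

An *agreement* is an incident pair $(x,\ell)$ with $P_\ell(x)=f(x)$. Let $k_\ell$ be the number of agreements on $\ell$. On a nonvertical line $Y=aX+b$, we regard $P_\ell$ as a polynomial in $X$. We say that $G\in\mathbb F_q[X,Y,Z]$ *covers* this line if
$$G(X,aX+b,P_\ell(X))=0\quad\text{in }\mathbb F_q[X].$$
Vertical lines are never counted as covered. Write $t(G)$ for the total degree of $G$ in $X,Y$.

**Proposition 6.** There is a product $G$ of distinct irreducible polynomials of positive $Z$-degree, possibly the empty product, such that
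$$t(G)\le q/h,\qquad\deg_ZG\le50h,$$
and at most $3q^3/h$ agreements lie on lines not covered by $G$.

The proof occupies the rest of this section. Set
$$j=h-1,\qquad m=4h,\qquad M=100h^2.$$
By (2), we have $M<p$ and $dM<q$.

### 3.1 Interpolation

For $x=(x_1,x_2)\in\mathbb F_q^2$, define ideals of $\mathbb F_q[X,Y,Z]$ by
$$I_x=(X-x_1,\ Y-x_2),\qquad J_x=(X-x_1,\ Y-x_2,\ Z-f(x)).$$

**Lemma 7.** There is a nonzero $Q\in\mathbb F_q[X,Y,Z]$ with $t(Q)<hq$ and $\deg_ZQ\le M$ such that $Q\in I_x^{\,j}\cap J_x^{\,j+m}$ for every $x\in\mathbb F_q^2$.

*Proof.* Consider the span of the polynomials
$$(X^q-X)^{j-i}(Y^q-Y)^iX^aY^bZ^c,$$
where $0\le i\le j$, $a,b\ge0$, $a+b<q$, and $0\le c\le M$. Their leading monomials $X^{q(j-i)+a}Y^{qi+b}Z^c$ are distinct. The span therefore has dimension
$$h(M+1)\frac{q(q+1)}2>50h^3q^2.$$
Every element of the span satisfies the degree bounds and lies in every $I_x^{\,j}$.

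Fix $x$, and expand an element of the span in the monomials $(X-x_1)^a(Y-x_2)^b(Z-f(x))^c$. Only monomials with $a+b\ge j$ occur. Membership in $J_x^{\,j+m}$ requires the coefficients with $a+b+c<j+m$ to vanish. Writing $a+b=j+s$, the number of these linear conditions is at most
$$\sum_{s=0}^{m-1}(j+s+1)(m-s)\le(j+m)\frac{m(m+1)}2\le50h^3.$$
There are $q^2$ points, so a nonzero solution exists. ∎

Fix such a polynomial $Q$.

### 3.2 Vanishing along lines with many agreements

Let $K=\mathbb F_q(X)$. A nonvertical line $\ell:Y=aX+b$ determines a point
$$z_\ell=(aX+b,\ P_\ell(X))\in K^2.$$
Distinct lines give distinct points.

Call a nonvertical line *rich* if $k_\ell\ge2q/h$. For a rich line $\ell$ and $A\in K[Y,Z]$, expand $A$ in
$$U=Y-aX-b,\qquad V=Z-P_\ell(X).$$
Let $v_\ell(A)$ be the least weight of a monomial in this expansion, where $U$ has weight $q$ and $V$ has weight $k_\ell$. Set $v_\ell(0)=\infty$. The function $v_\ell$ is additive on products, and $v_\ell(A)=0$ exactly when $A(z_\ell)\ne0$.

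**Lemma 8.** Every rich line satisfies $v_\ell(Q)\ge3hk_\ell$.

*Proof.* Write $k=k_\ell$ and
$$Q(X,\ aX+b+U,\ P_\ell(X)+V)=\sum_{s,r}c_{s,r}(X)U^sV^r.$$
Each $c_{s,r}$ is a polynomial of degree at most $t(Q)+dM<(j+2)q$.

Let $\xi\in\mathbb F_q$ and $x=(\xi,a\xi+b)$. In the coordinates $X,U,V$, the ideal $I_x$ is $(X-\xi,U)$. Hence $c_{s,r}$ has order at least $j-s$ at $\xi$.

If $(x,\ell)$ is an agreement, then $J_x=(X-\xi,U,V)$. In that case the order is at least $j+m-s-r$. Both lower bounds remain true when they are negative.

For $c_{s,r}\ne0$, summing its orders over $\xi\in\mathbb F_q$ gives
$$q(j-s)+k(m-r)\le(j+2)q.$$
Thus $qs+kr\ge4hk-2q\ge3hk$. ∎

### 3.3 Factors of high multiplicity

Factor $Q$ over $\mathbb F_q$ as
$$Q=W(X,Y)\prod_iH_i^{e_i},$$
where the $H_i$ are pairwise non-associate irreducible polynomials of positive $Z$-degree and $e_i\ge1$. Define
$$G=\prod_{i:\ e_i\ge2h}H_i,\qquad R=\prod_{i:\ e_i<2h}H_i^{e_i}.$$

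**Lemma 9.** At most $3q^3/h$ agreements lie on lines not covered by $G$.

*Proof.* Let $\mathcal B$ be the set of rich lines $Y=aX+b$ that are not covered by $G$ and for which $Y-aX-b$ does not divide $W$. We first prove
$$\sum_{\ell\in\mathcal B}k_\ell\le67hq^2.\tag{3}$$
Assume $\mathcal B$ is nonempty. For $\ell\in\mathcal B$, the polynomial $Q/R$ is nonzero at $z_\ell$. Hence
$$v_\ell(R)=v_\ell(Q)\ge3hk_\ell.$$
In particular, $R\neq1$.

By Gauss's lemma, the $H_i$ remain irreducible and non-associate in $K[Y,Z]$. Let $H$ be an irreducible factor of $R$, with multiplicity $e<2h$. Then
$$\partial_Z^{\,e}R\equiv e!\,(H_Z)^e\,(R/H^e)\pmod H.$$
Since $0<\deg_ZH\le M<p$, the derivative $H_Z$ is nonzero and is not divisible by $H$. Also $e<p$. Thus $H$ does not divide $\partial_Z^{\,e}R$.

Consider the $K$-span of the derivatives $\partial_Z^{\,e}R$ with $0\le e<2h$. For each irreducible factor of $R$, its multiples form a proper subspace of this span. Since $K$ is infinite, finitely many proper subspaces do not cover the span. It therefore contains a nonzero polynomial $R^*$ coprime to $R$.

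Each $Z$-derivative lowers $v_\ell$ by at most $k_\ell$, so $v_\ell(R^*)\ge hk_\ell$ for $\ell\in\mathcal B$. Lemma 3 gives
$$i_{z_\ell}(R,R^*)\ge\frac{3hk_\ell\cdot hk_\ell}{qk_\ell}=\frac{3h^2k_\ell}{q}.$$
Both $R$ and $R^*$ have $Y$-degree at most $hq$ and $Z$-degree at most $M$. The points $z_\ell$ are distinct, so Bézout's theorem yields
$$\frac{3h^2}{q}\sum_{\ell\in\mathcal B}k_\ell\le2hqM=200h^3q.$$
This proves (3).

Every other uncovered line is of one of three kinds.

- Vertical lines carry at most $q^2$ agreements.
- Nonvertical lines that are not rich carry at most $2q^3/h$ agreements.
- Fewer than $hq$ lines divide $W$, and they carry at most $hq^2$ agreements.

The total is at most $2q^3/h+69hq^2$. This is at most $3q^3/h$, because $100h^2<q$. ∎

### 3.4 The degree of $G$

Since $G^{2h}$ divides $Q$, we have $\deg_ZG\le50h$ and $t(G)\le q/2$. We now improve the second bound.

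**Lemma 10.** We have $t(G)\le q/h$.

*Proof.* For nonzero $A\in\mathbb F_q[X,Y,Z]$, let $\nu_x(A)$ be the largest $\nu$ with $A\in I_x^\nu$. Equivalently, it is the least multiplicity at $x$ among the coefficients of $A$ as a polynomial in $Z$. Define
$$\Delta(A)=q\,t(A)-\sum_{x\in\mathbb F_q^2}\nu_x(A).$$
Both $t$ and $\nu_x$ are additive on products, so $\Delta$ is too. The multiplicity Schwartz–Zippel lemma, applied to one nonzero coefficient, shows that $\Delta(A)\ge0$.

Lemma 7 gives $\Delta(Q)\le hq^2-jq^2=q^2$. As $G^{2h}$ divides $Q$, it follows that
$$\Delta(G)\le\frac{q^2}{2h}.\tag{4}$$

Every irreducible factor of $G$ involves $Z$. The $Z$-coefficients of $G$ therefore have no common nonconstant factor over $\mathbb F_q$, and hence none over $\overline{\mathbb F}_q$. Choose a nonzero coefficient $g$. By avoiding finitely many proper subspaces, choose a nonzero $\overline{\mathbb F}_q$-linear combination $g'$ of the coefficients that is coprime to $g$.

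Both $g$ and $g'$ have degree at most $t(G)$ and multiplicity at least $\nu_x(G)$ at each $x$. Bézout's theorem gives
$$\sum_x\nu_x(G)\le\sum_x\nu_x(G)^2\le t(G)^2.$$
Using $t(G)\le q/2$, we obtain
$$\Delta(G)\ge q\,t(G)-t(G)^2\ge q\,t(G)/2.$$
Comparison with (4) proves the lemma. ∎

Lemmas 9 and 10 prove Proposition 6.

## 4. Soundness in the plane

**Proposition 11.** Under (2), there is a list of at most $50h$ bivariate polynomials of total degree at most $d$ such that
$$\Pr_{x\in\ell}\big[P_\ell(x)=f(x)\text{ and no member of the list restricts to }P_\ell\big]\le7/h.$$

*Proof.* Take $G$ from Proposition 6. The list consists of all $F\in\mathbb F_q[X,Y]$ of degree at most $d$ with $G(X,Y,F)=0$. It has at most $\deg_ZG\le50h$ members.

If $G=1$, no line is covered and Proposition 6 already gives the result. Otherwise put $T=3q/(2h)$. By (2),
$$t(G)+d\deg_ZG\le q/h+50hd\le T.$$

Discard four classes of agreements, in order.

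1. Discard agreements on uncovered lines. There are at most $3q^3/h$.

2. Discard agreements on lines covered by both $G$ and $G_Z$. Since $G$ is squarefree and $0<\deg_ZG<p$, the resultant $\operatorname{Res}_Z(G,G_Z)$ is nonzero. Its degree is at most $2t(G)\deg_ZG\le100q$. It lies in the ideal $(G,G_Z)$, so each line in question gives a distinct linear factor of it. These lines carry at most $100q^2\le q^3/h$ agreements.

3. Discard the remaining agreements $(x,\ell)$ with $G_Z(x,f(x))=0$. On each remaining line, $G_Z(X,aX+b,P_\ell(X))$ is a nonzero polynomial of degree at most $T$. This removes at most $Tq^2$ agreements.

4. Discard all agreements at points that have at most $T$ remaining agreements. This removes at most $Tq^2$ more.

In total, we discard at most $7q^3/h$ of the $q^2(q+1)$ incident pairs. It suffices to show that each surviving agreement lies on a line explained by the list.

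Let $x$ be a point with a surviving agreement, and translate $x$ to the origin. Then $G(0,0,f(x))=0$ and $G_Z(0,0,f(x))\ne0$. Let $\Phi(X,Y)$ be the power series root of $G$ with constant term $f(x)$. Let $F$ be its truncation to total degree at most $d$.

Suppose $(x,\ell)$ survives, where $\ell$ is $Y=aX$. Both $\Phi(X,aX)$ and $P_\ell(X)$ are roots of $G(X,aX,Z)$ with constant term $f(x)$. They are equal by uniqueness in Hensel's lemma. Truncating gives $F|_\ell=P_\ell$.

Thus $G(X,Y,F(X,Y))$ vanishes identically on more than $T$ lines. Its degree is at most $T$, so it is zero. Hence $F$ is in the list, and it explains every surviving agreement at $x$. ∎

## 5. Proof of Theorem 1

Distinct polynomials of degree at most $d$ agree on at most a $d/q\le\sigma^2$ fraction of points. Lemma 4 therefore gives
$$\sum_{F\in\mathcal F}\operatorname{agr}(f,F)\le2,\qquad|\mathcal F|\le1/\sigma.\tag{5}$$

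By enlarging $C$, we may assume that $\sigma$ is below any fixed positive constant. In particular, assume $\sigma\le1/20$ and $q>\max\{C_0,1000\}\,d$. Let $h$ be the largest integer below $1/(10\sigma)$. Then (2) holds and $h\ge1/(20\sigma)$.

In this section, "polynomial" means a polynomial of total degree at most $d$.

### 5.1 A decoder on lines

For a line $\lambda$, let $\mathcal D(\lambda)$ be the set of polynomials on $\lambda$ that agree with $f$ on at least $q/h$ points. Lemma 4 gives $|\mathcal D(\lambda)|\le2h$.

For $x\in\lambda$, let $D(x,\lambda)$ be the member of $\mathcal D(\lambda)$ taking the value $f(x)$ at $x$, if there is exactly one such member. Otherwise put $D(x,\lambda)=\bot$.

Every polynomial $g$ on $\lambda$ satisfies
$$\#\{x\in\lambda:\ g(x)=f(x),\ D(x,\lambda)\ne g\}\le q/h.\tag{6}$$
This is immediate if $g\notin\mathcal D(\lambda)$. If $g\in\mathcal D(\lambda)$, then at each counted point $g$ agrees with another member of $\mathcal D(\lambda)$. There are at most $2hd\le q/h$ such points.

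Apply Proposition 11 in every plane $\pi$ to obtain a list for that plane. For each line $\ell\subset\pi$, fix a polynomial $F_{\pi,\ell}$ on $\pi$ that extends $P_\ell$. Choose it from the list of $\pi$ whenever possible.

Now choose a uniform point $x$, a uniform plane $\pi\ni x$, and independent uniform lines $\ell,\lambda$ of $\pi$ through $x$. Consider the event
$$E:\qquad P_\ell(x)=f(x)\quad\text{and}\quad D(x,\lambda)\ne F_{\pi,\ell}|_\lambda.$$

**Lemma 12.** We have $\Pr[E]\le9/h$.

*Proof.* Condition on $\pi$, and let its list be $F_1,\dots,F_N$, where $N\le50h$. Lines $\ell$ for which $F_{\pi,\ell}$ is outside the list contribute at most $7/h$.

Let $\theta_i$ be the fraction of lines of $\pi$ with $F_{\pi,\ell}=F_i$, so that $\sum_i\theta_i\le1$. For $x\in\pi$, put
$$b_i(x)=\Pr_{\lambda:\ x\in\lambda\subset\pi}\big[F_i(x)=f(x),\ D(x,\lambda)\ne F_i|_\lambda\big].$$
By (6), $b_i$ has mean at most $1/h$. By (1), the remaining contribution to $\Pr[E]$ is at most
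$$\sum_i\left(\frac{\theta_i}h+\sqrt{\frac{\theta_i}{hq}}\right)\le\frac1h+\sqrt{\frac{50}q}\le\frac2h.\qquad∎$$

### 5.2 Good points determine global polynomials

Put
$$\alpha(x)=\Pr_{\ell\ni x}[P_\ell(x)=f(x)],\qquad\phi(x)=\Pr[E\mid x].$$
Call $x$ *good* if $\alpha(x)\ge4000/q$ and $\phi(x)\le\alpha(x)/2000$. Lemma 12 gives
$$\Pr_{x\in\ell}[P_\ell(x)=f(x),\ x\text{ is not good}]\le\frac{4000}q+\frac{18000}h.\tag{7}$$

**Lemma 13.** For every good $x$, there is $F_x\in\mathcal F$ such that $D(x,\lambda)=F_x|_\lambda$ for at least a $0.97$ fraction of the lines $\lambda\ni x$.

*Proof.* For a plane $\pi\ni x$, let $\alpha(x,\pi)$ be the fraction of lines of $\pi$ through $x$ on which the test accepts at $x$. Put
$$e(\pi)=\min_F\ \Pr_{\lambda:\ x\in\lambda\subset\pi}[D(x,\lambda)\ne F|_\lambda],$$
where $F$ ranges over polynomials on $\pi$. Let $F_\pi$ attain the minimum. Since $F_{\pi,\ell}$ does not depend on $\lambda$,
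$$\phi(x)\ge\mathbb E_\pi[\alpha(x,\pi)e(\pi)].$$

Apply Lemma 5 to the set of lines through $x$, sampled by a random plane through $x$. Chebyshev's inequality gives
$$\Pr_\pi[\alpha(x,\pi)<\alpha(x)/2]\le\frac4{(q+1)\alpha(x)}\le0.001.$$
Consequently,
$$\mathbb E_\pi e(\pi)\le0.001+2\phi(x)/\alpha(x)\le0.002.\tag{8}$$

Define a new point table $g$ as follows. For $y\ne x$, let $g(y)$ be the value of $D(x,\overline{xy})$ at $y$, or $0$ if the decoder returns $\bot$. Put $g(x)=f(x)$.

Define a new line table as well. To a line $\mu\not\ni x$, assign $F_\pi|_\mu$, where $\pi$ is the plane spanned by $x$ and $\mu$. To lines through $x$, assign $0$.

Choose a uniform incident pair $y\in\mu$. The probability that $x\in\mu$ is at most $1/q\le0.001$. Conditional on $x\notin\mu$, the flag $x\in\overline{xy}\subset\pi$ is uniform among such flags, by invariance under affine bijections fixing $x$. The new tables pass the test whenever $D(x,\overline{xy})=F_\pi|_{\overline{xy}}$. By (8), they are rejected with probability at most $0.003$.

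The low-error test now gives a polynomial $F_x$ that differs from $g$ on at most $0.012\,q^n$ points.

There are at least $q^{n-1}$ lines through $x$, and they are disjoint away from $x$. If $D(x,\lambda)\notin\{\bot,F_x|_\lambda\}$, then $g$ and $F_x$ differ on at least $q-1-d\ge q/2$ points of $\lambda\setminus\{x\}$. This happens for at most a $0.024$ fraction of the lines through $x$. By (8), the decoder returns $\bot$ on at most a $0.002$ fraction of them. This proves the claimed bound of $0.97$.

Finally, every decoded polynomial agrees with $f$ on at least $q/h$ points of its line. Hence
$$\operatorname{agr}(f,F_x)\ge0.97\left(\frac1h-\frac1q\right)\ge\frac1{2h}\ge2\sigma,$$
so $F_x\in\mathcal F$. ∎

### 5.3 Conclusion

Fix an agreement $(x,\ell)$ with $x$ good and $P_\ell\ne F_x|_\ell$. We claim that $\Pr[E\mid x,\ell]\ge1/2$.

Given $(x,\ell)$, the line $\lambda$ equals $\ell$ with probability $1/(q+1)$. Otherwise it is uniform among the other lines through $x$. Its distribution is thus within total variation distance $1/(q+1)$ of uniform. By Lemma 13, we have $D(x,\lambda)=F_x|_\lambda$ with probability at least $0.97-1/(q+1)$.

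For every plane $\pi\supset\ell$, the polynomials $F_{\pi,\ell}$ and $F_x|_\pi$ are distinct. They have the same restriction to at most $d$ lines. Therefore
$$\Pr[E\mid x,\ell]\ge0.97-\frac{d+1}{q+1}\ge\frac12,$$
as claimed.

By Lemma 12, such agreements have total probability at most $18/h$. Together with (7), this bounds the probability in part (a) by
$$\frac{4000}q+\frac{18018}h\le\frac{20000}h\le400000\,\sigma.$$
This proves (a).

For (b), assign each line explained by $\mathcal F$ to one member that explains it. Let $\theta_F$ be the fraction of lines assigned to $F$, and let $\alpha_F=\operatorname{agr}(f,F)$. Apply (1) to the indicator of the agreement set of each $F$. By (5) and Cauchy–Schwarz,
$$\varepsilon-400000\,\sigma\le\sum_{F\in\mathcal F}\left(\theta_F\alpha_F+\sqrt{\theta_F\alpha_F/q}\right)\le\max_{\deg F\le d}\operatorname{agr}(f,F)+\sqrt{2/q}.$$
Since $\sqrt{2/q}\le2\sigma$, part (b) follows. ∎

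## 6. Proof of Theorem 2

We tile almost all of the plane with sheared copies of the standard extremal grid for point-line incidences [Ele02], and give each copy its own constant value. Implied constants in this section may depend on $d$ and $\gamma$.

First take $n=2$, and identify $\mathbb F_p$ with $\{0,\dots,p-1\}$. Put
$$k=\lfloor\gamma\sqrt p\rfloor,\qquad N=\lfloor p/k\rfloor,\qquad B=\lfloor p/k^2\rfloor.$$
Then $1\le B=O(1)$. Partition $\mathbb F_p$ into $B$ intervals, each of length between $k^2$ and $2k^2$. For $0\le i<N$ and each interval $J$, define the *cell*
$$\{(x,y):\ ik\le x<(i+1)k,\quad (y-ikx)\bmod p\in J\}.$$
The $NB=O(\sqrt p)$ cells partition the columns $x<Nk$. Each cell has at most $2k^3$ points.

**Labels.** Label the cells by a uniformly random injection into $\mathbb F_p$. Say that $F\in\mathbb F_p[X]$ *hits* a cell if $F(x)$ equals its label for one of its $k$ columns $x$.

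Put $s=\lceil\log p\rceil$. For large $p$, a fixed $F$ hits $s$ specified cells with probability at most $(2k/p)^s$. It therefore hits at least $s$ cells with probability at most
$$\binom{NB}s(2k/p)^s\le\frac{(2B)^s}{s!}=p^{-\omega(1)}.$$
There are $p^{d+1}$ univariate polynomials of degree at most $d$. We may thus fix distinct labels such that each of these polynomials hits fewer than $s$ cells.

On each cell, let $f$ equal its label. On the fewer than $k$ remaining columns, put $f(x,y)=y^{d+1}$.

**Acceptance.** Consider a line $y=(ik+u)x+b$ with $0\le i<N$ and $0\le u<k$. At its $k$ points with $x=ik+v$ and $0\le v<k$, we have
$$y-ikx=(b+uik)+uv,\qquad0\le uv<k^2.$$
These values lie among $k^2$ cyclically consecutive residues, which meet at most two of the intervals. So at least $k/2$ points of the line lie in one cell. Assign the label of that cell to the line, as a constant polynomial. Assign $0$ to all other lines.

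The lines just considered number $Nkp=(1-o(1))p^2$. The acceptance probability is therefore at least
$$(1-o(1))\frac{k}{2p}=(\gamma/2-o(1))p^{-1/2}.$$

**Global agreement.** Let $F(X,Y)$ have degree at most $d$. It agrees with $f$ on at most $(d+1)k$ points outside the cells. Inside the cells there are three cases.

- If $F$ is constant, it agrees with $f$ on at most one cell, and hence on at most $2k^3$ points.
- If $F$ is nonconstant and depends only on $X$, it hits fewer than $s$ cells. In each it agrees with $f$ on at most $d$ columns. This gives at most $2sdk^2=O(p\log p)$ points.
- If $F$ depends on $Y$, then $F(x,Y)$ is constant for at most $d$ values of $x$. In every other column, $f$ takes $B$ values, so there are at most $dB$ agreements. The total is at most $dp+dBp=O(p)$.

In every case, $\operatorname{agr}(f,F)\le(2\gamma^3+o(1))p^{-1/2}$.

For $n>2$, compose $f$ with the projection onto the first two coordinates. With probability $1-O(p^{-2})$, a random line projects bijectively onto a line of the plane, and that line is then uniform. Pull back its polynomial, and assign $0$ to the remaining lines. This preserves the acceptance bound. The agreement bound follows by fixing the last $n-2$ coordinates and averaging. ∎

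## References

- **[AS03]** S. Arora and M. Sudan. Improved low-degree testing and its applications. *Combinatorica* 23, 2003.
- **[CWYZ26]** A. Chiesa, G. Weissenberg, E. Yogev and K. Z. Zheng. Affine combiners for Reed–Solomon proximity gaps. arXiv preprint, November 2026.
- **[DKSS13]** Z. Dvir, S. Kopparty, S. Saraf and M. Sudan. Extensions to the method of multiplicities, with applications to Kakeya sets and mergers. *SIAM J. Comput.* 42, 2013.
- **[DKTZ26]** Q. Dao, S. D. Kominers, J. Thaler and K. Z. Zheng. Cube-root soundness is optimal for the line-versus-point test. ECCC TR26-147, revision 6, November 2026.
- **[Dys47]** F. J. Dyson. The approximation to algebraic numbers by rationals. *Acta Math.* 79, 1947.
- **[Ele02]** G. Elekes. Sums versus products in number theory, algebra and Erdős geometry. In *Paul Erdős and His Mathematics II*, 2002.
- **[FS95]** K. Friedl and M. Sudan. Some improvements to total degree tests. *ISTCS*, 1995.
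- **[Ful]** W. Fulton. *Algebraic Curves*. 2008 edition.
- **[GS99]** V. Guruswami and M. Sudan. Improved decoding of Reed–Solomon and algebraic-geometry codes. *IEEE Trans. Inform. Theory* 45, 1999.
- **[Har77]** R. Hartshorne. *Algebraic Geometry*. Springer, 1977.
- **[HKSS24]** P. Harsha, M. Kumar, R. Saptharishi and M. Sudan. An improved line-point low-degree test. *FOCS*, 2024. arXiv:2311.12752.
- **[KTZ26]** S. D. Kominers, J. Thaler and K. Z. Zheng. Improved soundness for the line-versus-point test. ECCC TR26-147, original version, 2026.
- **[Lew26]** M. Lewko. A Szemerédi–Trotter theorem in arbitrary fields. arXiv:2609.27023, 2026.
- **[PS94]** A. Polishchuk and D. Spielman. Nearly-linear size holographic proofs. *STOC*, 1994.
- **[RS96]** R. Rubinfeld and M. Sudan. Robust characterizations of polynomials with applications to program testing. *SIAM J. Comput.* 25, 1996.
- **[STV01]** M. Sudan, L. Trevisan and S. Vadhan. Pseudorandom generators without the XOR lemma. *J. Comput. System Sci.* 62, 2001.
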